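\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}\newtheorem{thm}{Theorem}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[definition]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Sw}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sm}{\mathsf m}
\newcommand{\sn}{\mathsf n}
\newcommand{\se}{\mathsf e}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
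\newcommand{\ls}{\lesssim}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Derivation of the Gross--Pitaevskii equation\\ for bound pairs of fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider $2N$ spin-$\frac12$ fermions in the attractive Hubbard model on $\Z^3$, spread over a region with diameter of order $N$. The coupling is fixed, and the only condition on it is that two particles form a bound state. Starting from the full many-body Schr\"odinger equation, we prove that a Bose--Einstein condensate of bound pairs with the appropriate energy stays condensed, and that its wave function solves the Gross--Pitaevskii equation. We also prove that the ground state in a trap is such a condensate, with energy given by the Gross--Pitaevskii functional. The non-linearity is determined by the exact scattering length of two pairs, which is positive and strictly smaller than the value obtained from a BCS state.

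The proof combines a counting functional with a representation of the Hubbard Hamiltonian as a sum of squares. This representation also yields the stability of equal-mass fermions with point interactions for all particle numbers.
\end{abstract}

\section{Introduction}

Since 2003, Bose--Einstein condensates have been produced from molecules that consist of two fermionic atoms \cite{GRJ,Jochim}. They realise one end of the BCS--BEC crossover \cite{Leggett,NSR}. A dilute gas of such pairs is expected to obey the Gross--Pitaevskii equation, with a coupling constant fixed by the scattering of two pairs. The purpose of this article is to derive this description from the Schr\"odinger equation of the fermions.

We use the standard lattice model of the crossover, the attractive Hubbard model
\[
H_U=\dG_\up(-\Delta)+\dG_\dn(-\Delta)-U\sum_{x\in\Z^3}n_{x\up}n_{x\dn},\qquad n_{x\sigma}=c_{x\sigma}^*c_{x\sigma}.
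\]
It acts on the fermionic Fock space $\F$ over $\ell^2(\Z^3)\otimes\mathbb C^2$, with vacuum $\Omega$ and number operator $\mathcal N$. The lattice operator $-\Delta$ has symbol $\varepsilon(p)=2\sum_i(1-\cos p_i)$. There is a threshold $U_c>0$ such that
\begin{equation}\label{Eb}
\frac1U=\int_{[-\pi,\pi]^3}\frac{1}{2\varepsilon(p)+E_b}\,\frac{\mathrm dp}{(2\pi)^3}
\end{equation}
has a solution $E_b>0$ exactly when $U>U_c$. In this case, two fermions of opposite spin have a bound state with energy $-E_b$ and relative wave function
\[
\alpha=\frac{\omega^{-1}\delta_0}{\norm{\omega^{-1}\delta_0}},\qquad \omega:=-\Delta+\tfrac12E_b .
\]
The function $\alpha$ is positive, even and exponentially decaying. We subtract the binding energy and set
\[
H:=H_U+\tfrac12E_b\,\mathcal N .
\]

Let $\F_N$ be the sector with $N$ particles of each spin. The size of a pair and the scattering length of two pairs are of order one. The Gross--Pitaevskii regime is therefore the one in which the gas has diameter of order $N$ and evolves over times of order $N^2$:
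\begin{equation}\label{SE}
\ii\partial_t\Psi_N(t)=N^2H\Psi_N(t),\qquad \Psi_N(0)\in\F_N .
\end{equation}
We show that \eqref{SE} preserves condensation of pairs, and that the centre-of-mass wave function solves
\begin{equation}\label{GP}
\ii\partial_t\varphi=-\kappa\Delta\varphi+g|\varphi|^2\varphi\quad\text{on }\R^3,\qquad
\kappa=\tfrac12\sum_r\alpha(r)\alpha(r+e_1),\qquad g=8\pi\kappa\,a_{\mathrm{dd}} .
\end{equation}
Here $(2\kappa)^{-1}$ is the mass of a pair, and $a_{\mathrm{dd}}$ is the pair--pair (dimer--dimer) scattering length of the four-body problem.

\medskip
For elementary bosons, the Gross--Pitaevskii limit is well understood. The ground state was treated by Lieb, Seiringer and Yngvason \cite{LSY,LS} (see also \cite{NRS}). The dynamics was treated by Erd\H os, Schlein and Yau \cite{ESY}, by Pickl \cite{Pickl}, and by Benedikter, de Oliveira and Schlein \cite{BOS}. Later extensions include strong confinement \cite{Bossmann} and three-body interactions \cite{TV}.

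For pairs of fermions, the closest results are those of Hainzl and Seiringer \cite{HSei} on the energy and of Hainzl and Schlein \cite{HSch} on the dynamics; see also \cite{BHS,FLS,CC}. These works consider the same scaling in the continuum, but they start from BCS or Bogoliubov--Hartree--Fock theory, where only quasi-free states are allowed. This restriction changes the limiting equation. For contact interactions with two-body scattering length $a_2$, it gives $a_{\mathrm{dd}}=2a_2$, whereas the four-body calculation of Petrov, Salomon and Shlyapnikov \cite{PSS} gives $a_{\mathrm{dd}}\approx0.6\,a_2$. We are not aware of an earlier derivation of Gross--Pitaevskii theory, static or dynamic, from a fermionic many-body Hamiltonian.

\medskip
Our strategy comes from Bo\ss mann's work \cite{Bossmann}, which builds on \cite{Pickl}. One counts the particles outside the condensate with a regularised square-root weight, controls their kinetic energy by the difference between the many-body and the effective energy, and applies Gr\"onwall's inequality. Two further devices are taken from there. The short-scale correlations are kept only to first order, and a short-range potential is exchanged for a spread-out one with the same integral by an integration by parts.

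In \cite{Bossmann,Pickl}, all energy estimates rest on the positivity of the interaction. Here the interaction is attractive, and there is no potential between pairs: they repel each other only through the Pauli principle. Moreover, the energy of interest is of order $N^{-1}$, against a binding energy of order $N$. The main new ingredient is an exact representation of $H$ as a sum of squares (Proposition~\ref{prop:sos}), which takes the place of positivity.

Section~\ref{sec:main} states the results, and Section~\ref{sec:proof} deduces them from four propositions. The sum of squares and the four-body problem are treated in Section~\ref{sec:prel}, and the many-body limit in Section~\ref{sec:props}. Section~\ref{sec:point} contains the application to point interactions.

\medskip
\noindent\textbf{Notation.}
We write $A\ls B$ if $A\le CB$ with $C$ independent of $N$. The constant may depend on $U$ and on fixed test functions. We set $\Sw=\Sw(\R^3)$, $\lr x=1+|x|$, $\alpha_x=\alpha(\cdot-x)$ and $c_\sigma(h)=\sum_x\overline{h(x)}c_{x\sigma}$. Scalar products are antilinear in the first entry.

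Vectors are identified with their coefficients in the occupation number basis, with creation operators in lexicographic order. If $F$ has summable coefficients, $c^*(F)$ is the combination of creation operators with $c^*(F)\Omega=F$, and $c(F)$ is its adjoint. Thus $\norm{c(F)}\le\norm F_{\ell^1}$.

An operator is \emph{local} if it is a polynomial in $c,c^*$ whose kernels decay faster than any power in all variables. Local operators are bounded and form a $*$-algebra. A formal vector with bounded particle number is \emph{tempered} if its coefficients are polynomially bounded. Local operators and $H$ act on tempered vectors by duality. Translation by $X\in\Z^3$ is denoted by a subscript, as in $O_X$ and $F_X$.

\section{Main result}\label{sec:main}

For $\beta\in\F_1=\ell^2(\Z^3\times\Z^3)$, let $B(\beta)=\sum_{x,y}\overline{\beta(x,y)}\,c_{y\dn}c_{x\up}$. The Cauchy--Schwarz inequality gives Yang's bound \cite{Yang},
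\begin{equation}\label{Yang}
\norm{B(\beta)\Psi}\le\sum_x\norm{\beta(x,\cdot)}\,\norm{c_{x\up}\Psi}\le\sqrt N\,\norm\beta\,\norm\Psi,\qquad\Psi\in\F_N .
\end{equation}
For $f\in\Sw$, we set
\[
\beta_f(x,y)=N^{-3/2}f\Big(\frac{x+y}{2N}\Big)\alpha(x-y),\qquad \sa(f)=N^{-1/2}B(\beta_f).
\]
By Poisson summation, $\norm{\beta_f}^2=\norm f_2^2+O(N^{-k})$ for every $k$.

\begin{definition}
Unit vectors $\Psi_N\in\F_N$ \emph{condense} in the normalised function $\varphi\in L^2(\R^3)$ if $\norm{\sa(f)\Psi_N}^2\to|\lr{f,\varphi}|^2$ for all $f\in\Sw$.
\end{definition}

For $\varphi\in\Sw$, this implies that the occupation of the pair state $\beta_\varphi$ asymptotically reaches the maximum allowed by \eqref{Yang}.

To define the scattering length, call a tempered vector with two particles of each spin \emph{invariant} if it is fixed by all translations. For such vectors, let $(\psi,\psi')$ be the scalar product per lattice site, that is, the sum of $\overline\psi\psi'$ over configurations modulo translations. Let $\X$ be the space of invariant vectors $\sum_XF_X$ with $F\in\F_2$ finitely supported. Two uncorrelated pairs at rest are described by the invariant vector
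\[
\psi_0=\tfrac12\Big(\sum_{x,y}\alpha(x-y)\,c^*_{x\up}c^*_{y\dn}\Big)^2\Omega .
\]
By \eqref{Hpsi0} below, $H\psi_0$ decays exponentially in all relative coordinates.

\begin{definition}\label{def:g}
The coupling constant $g$ and the scattering length $a_{\mathrm{dd}}$ are given by
\[
\tfrac12g=4\pi\kappa\,a_{\mathrm{dd}}:=\inf_{\chi\in\X}\big(\psi_0+\chi,\,H(\psi_0+\chi)\big).
\]
We write $g_{\mathrm{BCS}}:=2(\psi_0,H\psi_0)$ for the value obtained with $\chi=0$.
\end{definition}

This is the variational principle for the zero-energy scattering problem. For elementary bosons, the same formula is the usual variational definition of the scattering length \cite[Appendix~C]{LSSY}. The effective energy is
\[
\E(u)=\int_{\R^3}\Big(\kappa|\nabla u|^2+\frac g2|u|^4\Big),
\]
with $\E(u)=\infty$ for $u\notin H^1$. Our assumptions are the following.

\begin{itemize}
\item[A1] \emph{Interaction.} $U>U_c$ is fixed.
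\item[A2] \emph{Initial data.} The unit vectors $\Psi_N(0)\in\F_N$ condense in some $\varphi_0\in\Sw$, and
\[
N\lr{\Psi_N(0),H\Psi_N(0)}\to\E(\varphi_0).
\]
\item[A3] \emph{Trap.} $V:\R^3\to[0,\infty)$ is continuous, polynomially bounded and tends to $\infty$ at infinity. We set $H^V=H+\frac1{2N^2}\sum_{x,\sigma}V(x/N)\,n_{x\sigma}$.
\end{itemize}

Lemma~\ref{lem:four} shows that A1 implies
\[
0<g<g_{\mathrm{BCS}} .
\]
We use two known facts about the effective theory with $g>0$. For $\varphi_0\in\Sw$, equation \eqref{GP} has a unique solution $\varphi\in C^1(\R;\Sw)$, which conserves the $L^2$ norm and $\E$ \cite{Caz,HNT}. Under A3, the functional $\E(u)+\int V|u|^2$ has a minimiser $\varphi_V$ on the unit sphere of $L^2$, unique up to a phase \cite{LSY}. We denote the minimum by $e_V$.

\begin{thm}\label{thm:dyn}
Assume A1 and A2. Let $\Psi_N(t)$ solve \eqref{SE}, and let $\varphi(t)$ solve \eqref{GP} with $\varphi(0)=\varphi_0$. Then $\Psi_N(t)$ condenses in $\varphi(t)$ for every $t\ge0$, and for every $T<\infty$,
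\[
\lim_{N\to\infty}\ \sup_{t\in[0,T]}\Big|1-\frac1N\norm{B(\beta_{\varphi(t)})\Psi_N(t)}^2\Big|=0 .
\]
\end{thm}

\begin{thm}\label{thm:gs}
Assume A1 and A3. Then
\[
\lim_{N\to\infty}N\inf\operatorname{spec}\big(H^V|_{\F_N}\big)=e_V .
\]
Any unit vectors $\Psi_N\in\F_N$ with $N\lr{\Psi_N,H^V\Psi_N}\to e_V$ condense in $\varphi_V$ and satisfy $N\lr{\Psi_N,H\Psi_N}\to\E(\varphi_V)$.
\end{thm}

\begin{remark}
\begin{enumerate}
\item For a harmonic trap, $\varphi_V\in\Sw$. By Theorem~\ref{thm:gs}, the ground state then satisfies A2, and Theorem~\ref{thm:dyn} describes its expansion after the trap is removed.
\item The energy of the BCS state $B^*(\beta_\varphi)^N\Omega$ is given by the Gross--Pitaevskii functional with coupling $g_{\mathrm{BCS}}$ (Proposition~\ref{prop:trial} with $\chi=0$). For every $U>U_c$, this differs from the true coupling.
\item No strong-coupling expansion is made, and $U$ may be arbitrarily close to $U_c$. However, $U$ is fixed as $N\to\infty$. We obtain no rate of convergence, and the theorems do not address the thermodynamic limit.
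\end{enumerate}
\end{remark}

\section{Proof of the main result}\label{sec:proof}

\subsection{The Hamiltonian as a sum of squares}

For $s\in\R$, let $\eta_s^\pm=\omega^{\pm\frac12+\ii s}\delta_0$. The symbol of $\omega$ is smooth and strictly positive. Hence these functions decay rapidly, and their weighted $\ell^1$ norms grow at most polynomially in $s$. Note that $\overline{\eta^\pm_s}=\eta^\pm_{-s}$. Define the local operators
\begin{gather*}
D_s=c_\up^*(\eta_s^-)c_\up(\eta_s^+)-c_\dn^*(\eta_{-s}^-)c_\dn(\eta_{-s}^+),\\
P_s^\up=c_\up(\eta_s^-)c_\up(\eta_s^+),\qquad P_s^\dn=c_\dn(\eta_{-s}^-)c_\dn(\eta_{-s}^+).
\end{gather*}
We collect them in one map $\bA:\F\to\K$, where
\[
\bA\Psi=(D_s\Psi,P_s^\up\Psi,P_s^\dn\Psi)_{s\in\R},\qquad
\K=L^2(\R,\nu;\F^{\oplus3}),\qquad \mathrm d\nu=\frac{U\dd s}{2\cosh\pi s}.
\]

\begin{prop}\label{prop:sos}
On every sector of $\F$ with fixed particle numbers, $H=\sum_{X\in\Z^3}\bA_X^*\bA_X$. In particular, $H\ge0$.
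\end{prop}

If $\beta\in\F_1$ is viewed as a matrix, then $D_s\beta=|\eta_s^-\rangle\langle\eta_s^+|\beta-\beta|\eta_s^+\rangle\langle\eta_s^-|$. This vanishes for $\beta=\omega^{-1}$. So $D_s$ annihilates the pair at rest $\alpha(x-y)$, and hence also $\psi_0$. One may think of $D_s$ as a gradient and of $P^\sigma_s$ as the square root of a repulsive potential.

The identity was suggested by Lieb's spin reflection positivity \cite{Lieb}, together with the hyperbolic secant averages used for non-commutative Dirichlet forms \cite{Park,VW}. Its proof is a direct computation.

\subsection{The macroscopic limit}

Fix a free ultrafilter on $\mathbb N$. In the proofs, $\lim$ without a subscript is the limit along it. A bounded sequence converges if all such limits agree.

By a \emph{polynomial} we mean a polynomial $M(u)$ in finitely many variables $\lr{f,u}$ and $\overline{\lr{f,u}}$ with $f\in\Sw$. The operator $\widehat M$ is obtained by substituting $\sa(f)$ and $\sa(f)^*$ in normal order. The next lemma is a version of the Wigner measure construction of \cite{AN}.

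\begin{lem}\label{lem:mu}
For any unit vectors $\Psi_N\in\F_N$, there is a probability measure $\mu$ on the closed unit ball of $L^2(\R^3)$ such that, for all polynomials $M,M'$,
\[
\lim\lr{\widehat M\Psi_N,\widehat{M'}\Psi_N}=\int\overline MM'\dd\mu .
\]
The polynomials are dense in $L^2(\mu)$.
\end{lem}

\begin{proof}
The commutator $[B(\beta),B^*(\beta')]$ equals $\lr{\beta,\beta'}$ minus the second quantisations of two operators with trace norm at most $\norm\beta\norm{\beta'}$. For fermions, $\norm{\dG(A)}\le\operatorname{Tr}|A|$. Hence the $\sa(f)$ and their adjoints commute up to $O(N^{-1})$.

It follows that $L(M)=\lim\lr{\Psi_N,\widehat M\Psi_N}$ is a positive functional. By \eqref{Yang}, it satisfies $L(|\lr{f,u}M|^2)\le\norm f_2^2L(|M|^2)$. In the GNS representation, the $\lr{f,u}$ are therefore commuting normal operators with norm at most $\norm f_2$. Their joint spectral measure, for $f$ in an orthonormal basis, is the required $\mu$. Density follows from the Stone--Weierstrass theorem on the weakly compact ball.
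\end{proof}

We call $(\Psi_N)$ a \emph{low-energy sequence} if the $\Psi_N\in\F_N$ are unit vectors with $\lr{\Psi_N,H\Psi_N}\ls N^{-1}$.

\begin{prop}\label{prop:lower}
For a low-energy sequence, $f\in\Sw$ and $\sigma\in\{\up,\dn\}$,
\[
\lim N\lr{\Psi_N,H\Psi_N}\ge\int\E\dd\mu,\qquad
\lim\frac1N\sum_X|f(X/N)|^2\norm{c_{X\sigma}\Psi_N}^2=\int\norm{fu}_2^2\dd\mu .
\]
\end{prop}

\begin{prop}\label{prop:comm}
Let $(\Psi_N)$ be a low-energy sequence in the spectral subspace $\{H\le N^{-1/2}\}$. For $f\in\Sw$ and every polynomial $M$,
\[
\lim N^2\lr{\widehat M\Psi_N,[\sa(f),H]\Psi_N}=\int\overline M\,\lr{f,-\kappa\Delta u+g|u|^2u}\dd\mu .
\]
Moreover, $N^2\norm{[\sa(f),H]\Psi_N}\ls1$ and $N^3\norm{[\sa(f),[\sa(f),H]]\Psi_N}\ls1$, with constants controlled by a Schwartz seminorm of $f$.
\end{prop}

\begin{prop}\label{prop:trial}
Assume A3. For normalised $\varphi\in C_c^\infty(\R^3)$ and $\psi\in\psi_0+\X$, there are unit vectors $\Psi_N\in\F_N$ with
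\[
N\lr{\Psi_N,H^V\Psi_N}\to\int\Big(\kappa|\nabla\varphi|^2+V|\varphi|^2+(\psi,H\psi)\,|\varphi|^4\Big).
\]
\end{prop}

\subsection{Proof of Theorem~\ref{thm:dyn}}

Project the initial state onto $\{H\le N^{-1/2}\}$ and normalise it. Since $H\ge0$, this changes $\Psi_N(t)$ by $O(N^{-1/4})$ uniformly in $t$, and it does not increase the energy. We may therefore assume that $\Psi_N(t)$ lies in this subspace and that
\begin{equation}\label{energy}
\limsup_{N\to\infty}N\lr{\Psi_N(t),H\Psi_N(t)}\le\E(\varphi_0)=\E(\varphi(t)).
\end{equation}
The expectation value on the left does not depend on $t$.

Let $\delta\in(0,1)$. Approximating $\sqrt{1-y+\delta}$ in $C^1[0,1]$, we find a real polynomial $\sm(y)=\sum_k\sm_ky^k$ with
\[
\tfrac12\le\frac{\sm(y)}{\sqrt{1-y+\delta}}\le2,\qquad|\sm'(y)|\le\frac1{\sqrt{1-y+\delta}}\qquad(0\le y\le1).
\]
The counting functional is
\[
\Lambda_N(t)=\sum_k\sm_k\,\norm{\sa(\varphi(t))^k\Psi_N(t)}^2 .
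\]
Write $\sa=\sa(\varphi(t))$. The operator $[\sa,[\sa,H]]$ contains only annihilation operators, so
\[
[\sa^k,H]=k\,\sa^{k-1}[\sa,H]-\tbinom k2\sa^{k-2}[\sa,[\sa,H]].
\]
By Proposition~\ref{prop:comm},
\[
\frac{\mathrm d}{\mathrm dt}\norm{\sa^k\Psi_N}^2
=2k\operatorname{Re}\big\langle(\sa^*)^{k-1}\sa^k\Psi_N,\big(\sa(\partial_t\varphi)-\ii N^2[\sa,H]\big)\Psi_N\big\rangle+O(N^{-1}).
\]

Take any $t_N\in[0,T]$. Let $\varphi=\varphi(\lim t_N)$, and let $\mu$ be the measure of the sequence $\Psi_N(t_N)$. For $\norm u_2\le1$, put
\[
z=\lr{\varphi,u},\qquad w=u-z\varphi,\qquad\sn=(1-|z|^2)^{1/2}\ge\norm w_2 .
\]
The bounds in \eqref{Yang} and Proposition~\ref{prop:comm} allow us to replace $\varphi(t_N)$ by $\varphi$. Thus $\lim\Lambda_N(t_N)=\int\sm(|z|^2)\dd\mu\ge\frac12\int\sn\dd\mu$. In the derivative, the kinetic terms cancel by \eqref{GP}, and we obtain
\[
\lim\dot\Lambda_N(t_N)=2g\int\sm'(|z|^2)\operatorname{Im}\Big(\overline z\,\big\langle\varphi,(|u|^2-|\varphi|^2)w\big\rangle\Big)\dd\mu .
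\]
Here the last factor $u$ was replaced by $w$, because $z\varphi$ gives a real contribution. Now $|\sm'(|z|^2)|\,\norm w_2\le1$, and
\[
|u|^2-|\varphi|^2=-\sn^2|\varphi|^2+2\operatorname{Re}(\overline{z\varphi}\,w)+|w|^2 .
\]
With Sobolev's inequality, this yields
\begin{equation}\label{der}
\lim\dot\Lambda_N(t_N)\le C\int\big(\sn+\norm{\nabla w}_2^2\big)\dd\mu .
\end{equation}
Throughout this proof, $C$ depends only on $U$, $\varphi_0$ and $T$.

The kinetic energy of $w$ is controlled by the energy difference. With $h=-\kappa\Delta+g|\varphi|^2$,
\[
\E(u)-\E(\varphi)=\lr{u,hu}-\lr{\varphi,h\varphi}+\frac g2\big\lVert|u|^2-|\varphi|^2\big\rVert_2^2
\ge\kappa\norm{\nabla w}_2^2-3\norm{h\varphi}_2\,\sn .
\]
By Proposition~\ref{prop:lower} and \eqref{energy}, the left-hand side has non-positive $\mu$-integral. Hence \eqref{der} gives $\lim(\dot\Lambda_N-C\Lambda_N)(t_N)\le0$.

Since the times $t_N$ and the ultrafilter were arbitrary, $\dot\Lambda_N\le C\Lambda_N+o(1)$ uniformly on $[0,T]$. By A2, $\Lambda_N(0)\to\sm(1)\le2\sqrt\delta$. Gr\"onwall's inequality shows that each of the measures $\mu$ above satisfies
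\[
\int\sn\dd\mu\le4\,\mathrm e^{CT}\sqrt\delta .
\]
Neither $\mu$ nor $C$ depends on $\delta$. Therefore $u=z\varphi$ with $|z|=1$ almost surely, which gives both assertions.\qed

\subsection{Proof of Theorem~\ref{thm:gs}}

The upper bound follows from Proposition~\ref{prop:trial} by optimising over $\psi$ and $\varphi$.

Conversely, let $N\lr{\Psi_N,H^V\Psi_N}\ls1$. As $H$ and $V$ are non-negative, this is a low-energy sequence, and the rescaled densities are tight. Proposition~\ref{prop:lower} then shows that $\norm u_2=1$ almost surely. Approximating $V$ from below by functions $|f|^2$, it also gives
\[
\lim N\lr{\Psi_N,H\Psi_N}\ge\int\E\dd\mu,\qquad
\lim N\lr{\Psi_N,(H^V-H)\Psi_N}\ge\int\lr{u,Vu}\dd\mu .
\]
The right-hand sides add up to at least $e_V$. If the total energy tends to $e_V$, both inequalities are equalities, and $\mu$ is concentrated on the phase multiples of $\varphi_V$.\qed

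\section{Preliminaries}\label{sec:prel}

\subsection{Proof of Proposition~\ref{prop:sos}}

By \eqref{Eb}, $\norm{\eta_s^-}^2=\lr{\delta_0,\omega^{-1}\delta_0}=2/U$. The anticommutation relation for $c_\sigma(\eta^-_{\pm s})$ therefore gives
\[
D_s^*D_s+\sum_\sigma(P_s^\sigma)^*P_s^\sigma
=\frac2U\Big(c_\up^*(\eta_s^+)c_\up(\eta_s^+)+c_\dn^*(\eta_{-s}^+)c_\dn(\eta_{-s}^+)\Big)-Y_s-Y_s^*,
\]
where $Y_s=c_\up^*(\eta_s^+)c_\up(\eta_s^-)\,c_\dn^*(\eta_{-s}^-)c_\dn(\eta_{-s}^+)$. The translates of the bracket add up to $\dG_\up(\omega)+\dG_\dn(\omega)$, and $\nu(\R)=U/2$. This gives the one-body part of $H$.

On $\F_1$, let $S=\omega\otimes\omega^{-1}$, and let $\Pi$ be the projection onto $\{x=y\}$. The translates of $Y_s+Y_s^*$ add up to the interaction between opposite spins given by the two-body operator
\[
S^{\frac12+\ii s}\,\Pi\,S^{-\frac12-\ii s}+S^{-\frac12+\ii s}\,\Pi\,S^{\frac12-\ii s}.
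\]
Its kernel in momentum space is that of $\Pi$ multiplied by $r^{\ii s}(r^{1/2}+r^{-1/2})$. Here $r>0$ is the ratio of the values of $S$ at the outgoing and the incoming momenta. Since
\[
\int_\R\frac{r^{\ii s}}{\cosh\pi s}\dd s=\frac2{r^{1/2}+r^{-1/2}},
\]
the $\nu$-integral of this operator is $U\Pi$, whose second quantisation is $U\sum_xn_{x\up}n_{x\dn}$.\qed

\subsection{A priori estimates}

We describe pairs by the on-site field
\[
b_x=\frac{c_{x\dn}c_{x\up}}{\alpha(0)} .
\]
The next lemma is needed both for many-body states and for the four-body problem. For local $O$, let $q(O)\in[0,\infty]$ be one of
\[
q(O)=\Big(\sum_X\norm{O_X\Psi}^2\Big)^{1/2}\quad(\Psi\in\F_N),\qquad\qquad q(O)=\norm{O\psi}\quad(\psi\text{ invariant}).
\]
In both cases, $q$ is translation invariant and $q(O'O)\le\norm{O'}q(O)$. By Fatou's lemma, $q$ is countably subadditive for series whose kernels converge in all weighted $\ell^1$ norms. Put
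\[
\se^2=\int\big(q(D_s)^2+q(P_s^\up)^2+q(P_s^\dn)^2\big)\dd\nu .
\]
This equals $\lr{\Psi,H\Psi}$ in the first case and $\norm{\bA\psi}_\K^2$ in the second.

\begin{lem}\label{lem:apriori}
There is an exponent $k_0$ such that, with constants depending only on $U$,
\begin{enumerate}
\item $q(c_{x\sigma}c_{0\sigma})\ls\lr x^{k_0}\se$,
\item $q\big(c_{x\up}-c_\dn^*(\alpha_x)b_0\big)+q\big(c_{x\dn}+c_\up^*(\alpha_x)b_0\big)\ls\lr x^{k_0}\se$,
\item $q\big(c_{y\dn}c_{x\up}-\alpha(x-y)b_0\big)\ls(\lr x+\lr y)^{k_0}\se$. In particular, $q(b_{e_i}-b_0)\ls\se$.
\end{enumerate}
\end{lem}

\begin{proof}
For a rapidly decaying matrix $A$, define
\[
\pi(A)=\dG_\up(\omega^{-1/2}A\,\omega^{1/2})-\dG_\dn(\omega^{-1/2}A^T\omega^{1/2}).
\]
The map $\pi$ preserves commutators, and $\norm{\pi(A)}\ls\operatorname{Tr}|A|$. We shall repeatedly use
\begin{equation}\label{qcomm}
q([O,O'])\le\norm O\,q(O')+\norm{O'}\,q(O).
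\end{equation}

The logarithmic series shows that the kernel of $\log\omega$ is strictly negative between nearest neighbours. So we can fix a small $s_0>0$ such that $\omega^{\ii s_0}\delta_0$ vanishes neither at $0$ nor at its neighbours. By Chebyshev's inequality, there is $s\in[0,1]$ with
\[
q(D_s)+q(D_{s+s_0})+q(P_s^\up)+q(P_s^\dn)\ls\se .
\]
Let $E_{xy}$ be the matrix units of the orthonormal basis $(\omega^{\ii s}\delta_x)_x$. Then $\pi(E_{xx})$ is a translate of $D_s$. Also $D_{s+s_0}=\pi(Q)$ for a rank-one projection $Q=\sum Q_{xy}E_{xy}$. Its entries do not depend on $s$, and $Q_{0e}\ne0$ for $|e|=1$. We have
\[
Q':=[E_{00},[E_{ee},Q]]=-Q_{0e}E_{0e}-Q_{e0}E_{e0},\qquad Q'+[E_{00},Q']=-2Q_{0e}E_{0e}.
\]
Hence $q(\pi(E_{0e}))\ls\se$ by \eqref{qcomm}.

For more distant sites, use $E_{xy}=[E_{xz},E_{zy}]$ with $z$ in the middle of a shortest path. Each doubling of the distance costs a fixed factor, so $q(\pi(E_{xy}))\ls\lr{x-y}^{k_0}\se$ for some $k_0$. The powers $\omega^\zeta$ with $|\zeta|\le2$ are uniformly bounded for the norm $\norm h_*=\sum_x\lr x^{k_0}|h(x)|$. Expanding in the $E_{xy}$, we obtain for rapidly decaying $h,h'$
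\begin{equation}\label{qpi}
q\big(\pi(|h\rangle\langle h'|)\big)\ls\norm h_*\norm{h'}_*\,\se .
\end{equation}

(a) Let $h,h'$ be linearly independent. Choose $v$ in their span with $\lr{h,v}=0$ and $\lr{h',v}=1$. Let $A$ be the rank-one matrix for which the spin-up part of $\pi(A)$ is $c_\up^*(v)c_{x\up}$. Then
\[
[c_\up(h)c_\up(h'),\pi(A)]=c_\up(h)c_{x\up}.
\]
Apply this first with $(h,h')=(\eta_s^-,\eta_s^+)$ and $x=0$, and then with $(h,h')=(\delta_0,\eta_s^-)$. Both pairs are linearly independent, uniformly in $s\in[0,1]$, because $\omega$ is not constant. The claim for $\sigma=\up$ follows from \eqref{qcomm} and \eqref{qpi}. The other spin is treated in the same way.

(b) The operator $J_{xy}=c_\up^*(\alpha_y)c_{x\up}-c_\dn^*(\alpha_x)c_{y\dn}$ is a fixed multiple of $\pi(\omega^{-1/2}|\delta_y\rangle\langle\delta_x|\omega^{-1/2})$, so \eqref{qpi} applies to it. Now use (a) in the identities
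\begin{align*}
c_{0\up}J_{x0}&=\alpha(0)\big(c_{x\up}-c_\dn^*(\alpha_x)b_0\big)-c_\up^*(\alpha)c_{0\up}c_{x\up},\\
c_{0\dn}J_{0x}&=-\alpha(0)\big(c_{x\dn}+c_\up^*(\alpha_x)b_0\big)+c_\dn^*(\alpha)c_{0\dn}c_{x\dn}.
\end{align*}

(c) Multiply the first operator in (b) from the left by $c_{y\dn}$. The additional term $c_\dn^*(\alpha_x)c_{y\dn}b_0$ is covered by (a).
\end{proof}

\subsection{The four-body problem}

The anticommutation relations give
\begin{equation}\label{BH}
\begin{split}
[B(\beta),H]&=B(H\beta)+\mathcal R(\beta),\\
\mathcal R(\beta)&=U\alpha(0)\sum_{x,y}\overline{\beta(x,y)}\,\big(c^*_{x\dn}c_{y\dn}b_x+c^*_{y\up}c_{x\up}b_y\big).
\end{split}
\end{equation}
For $\beta(x,y)=\alpha(x-y)$, we have $H\beta=0$ and hence $H\psi_0=\frac12[B(\beta),\mathcal R(\beta)]^*\Omega$. Explicitly,
\begin{equation}\label{Hpsi0}
H\psi_0=\tfrac12\sum_XG_X,\qquad\text{where}\quad c(G)=2U\alpha(0)\,c_\dn(\alpha)c_\up(\alpha)\,b_0 .
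\end{equation}
If $\psi'\in\mathbb C\psi_0+\X$, then $\bA\psi'$ decays rapidly. Unfolding the sum over translations in Proposition~\ref{prop:sos} gives
\begin{equation}\label{unfold}
(H\psi',\psi)=(\psi',H\psi)=\lr{\bA\psi',\bA\psi}
\end{equation}
for $\psi\in\mathbb C\psi_0+\X$. For an arbitrary invariant $\psi$, the first and the last expression still agree, and so does the middle one if $\psi'\in\X$.

Let $\mathcal G$ be the closure of $\bA\X$ in $\K$, and let $\xi$ be the component of $\bA\psi_0$ orthogonal to $\mathcal G$. Definition~\ref{def:g} then reads
\[
\norm\xi^2=g/2 .
\]
For invariant $\psi$, let $\rho_\psi(r)=\lr{\Omega,b_rb_0\psi}$ be the amplitude for two pairs at distance $r$. For example, $\rho_{\psi_0}(r)=1-\alpha(r)^2/\alpha(0)^2$.

\begin{lem}\label{lem:four}
\begin{enumerate}
\item $0<g<g_{\mathrm{BCS}}$.
\item Let $\psi$ be invariant with $\bA\psi\in\K$. Suppose that, for some $\lambda\in\mathbb C$,
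\begin{equation}\label{growth}
\sum_{|r|\le R}|\rho_\psi(r)-\lambda|^2\le CR^2\qquad\text{for all }R\ge1 .
\end{equation}
Then $\lr{\xi,\bA\psi}=\lambda g/2$. If in addition $H\psi=0$, then $\lr{G,\psi}=\lambda g$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\psi\in\psi_0+\X$. Then $\rho_\psi(0)=0$, and $\rho_\psi-1$ decays rapidly. Since $1/\varepsilon$ is integrable, Fourier inversion gives $1\ls\sum_{r,i}|\rho_\psi(r+e_i)-\rho_\psi(r)|^2$. By invariance and Lemma~\ref{lem:apriori}(c), this sum equals
\[
\sum_{r,i}|\lr{\Omega,b_{-r}(b_{e_i}-b_0)\psi}|^2\ls\sum_i\norm{(b_{e_i}-b_0)\psi}^2\ls\norm{\bA\psi}^2 .
\]
Thus $g>0$. In particular $H\psi_0\ne0$, so $\chi=0$ is not a minimiser in Definition~\ref{def:g}.

(b) It suffices to show that $\chi=\psi-\lambda\psi_0$ satisfies $\bA\chi\in\mathcal G$. The first claim is then immediate. If $H\psi=0$, then $\bA\psi\perp\mathcal G$ by \eqref{unfold}. Hence $\bA\psi=\lambda\xi$, and \eqref{Hpsi0} gives $\lr{G,\psi}=2\lr{\bA\psi_0,\bA\psi}=\lambda g$.

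Let $d(r)=\norm{c_{r\up}c_{0\up}\chi}$ and $\gamma=c_{0\up}-c_\dn^*(\alpha)b_0$. By Lemma~\ref{lem:apriori}, $d$ is polynomially bounded and $\norm{\gamma\chi}<\infty$. Substitute $c_{x\up}=\gamma_x+c_\dn^*(\alpha_x)b_x$, first for $x=0$ and then for $x=r$. This gives
\[
d(r)\le\norm{c_{r\up}\gamma\chi}+\norm{b_0c_{r\up}\chi}
\le\norm{c_{r\up}\gamma\chi}+\norm{b_{-r}\gamma\chi}+|\rho_\chi(r)|+C\alpha(r)d(r),
\]
where the last term comes from $[b_0,c_\dn^*(\alpha_r)]$. Apart from $\rho_\chi$, all terms on the right are square summable in $r$. So \eqref{growth} implies
\begin{equation}\label{dgrowth}
\sum_{|r|\le R}d(r)^2\le CR^2 .
\end{equation}

Fix an even $\theta\in C_c^\infty(\R^3;[0,1])$ that equals $1$ on the unit ball. Let $\theta_R$ be multiplication by $\theta((x_1-x_2)/R)$, where $x_1,x_2$ are the positions of the spin-up particles. By \eqref{dgrowth}, $\theta_R\chi$ has finite norm per site, so it can be approximated by elements of $\X$ in that norm. Since $H$ is bounded for that norm, \eqref{unfold} shows that $\bA\theta_R\chi\in\mathcal G$.

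These vectors are bounded in $\K$, uniformly in $R\ge1$. For the components $P_s^\sigma$, this follows from $\norm{c_{x\sigma}c_{y\sigma}\theta_R\chi}\le\norm{c_{x\sigma}c_{y\sigma}\chi}$ and Lemma~\ref{lem:apriori}(a). For the component $D_s$, write $D_s\theta_R\chi=\theta_RD_s\chi+[D_s,\theta_R]\chi$. Only the spin-up part contributes to the commutator, and by \eqref{dgrowth},
\[
\norm{[c^*_{x\up}c_{y\up},\theta_R]\chi}^2\le\sum_z\Big|\theta\Big(\frac{y-z}R\Big)-\theta\Big(\frac{x-z}R\Big)\Big|^2d(y-z)^2\le C\lr{x-y}^4 .
\]
This can be summed against the kernel of $D_s$ and integrated in $s$.

As $R\to\infty$, $\bA\theta_R\chi$ converges to $\bA\chi$ coefficientwise, and therefore weakly in $\K$. The closed subspace $\mathcal G$ is weakly closed, so $\bA\chi\in\mathcal G$.
\end{proof}

\section{Proofs for the many-body limit}\label{sec:props}

Until Section~\ref{sec:trial}, $\Psi=\Psi_N$ is a low-energy sequence. Lemma~\ref{lem:apriori} thus holds with $\se\ls N^{-1/2}$. The symbols $\Phi,\Phi'$ denote bounded sequences of vectors with $N+O(1)$ particles of each spin, so that $\sum_X\norm{c_{X\sigma}\Phi}^2\ls N$. We write $(f_j)\subset\Sw$ for the Hermite basis of $L^2(\R^3)$.

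\subsection{Basic estimates}

\begin{lem}\label{lem:basic}
Let $f,f'\in\Sw$.
\begin{enumerate}
\item If $F,F'$ have summable coefficients, then
\[
N^{-3}\sum_X\big\langle f(X/N)c^*(F)_X\Phi,\,f'(X/N)c^*(F')_X\Phi'\big\rangle=\lr{f,f'}\lr{F,F'}\lr{\Phi,\Phi'}+o(1).
\]
\item Let $O$ be local and normally ordered. Suppose each of its monomials contains a creation operator and two annihilation operators of equal spin. Then $\sum_X|\lr{\Phi,O_X\Psi}|\ls\norm\Phi$. The kernel of $O$ may depend on $X$ and $N$, provided it is dominated by a fixed rapidly decaying function.
\item With $\sbb(f)=N^{-2}\sum_X\overline{f(X/N)}\,b_X$,
\[
\norm{(\sa(f)-\sbb(f))\Psi}+\norm{\big(N^{3/2}B(H\beta_f)-\sa(-\kappa\Delta f)\big)\Psi}\ls N^{-1}.
\]
\item Let $M$ be a polynomial and $M_j(u)=M(u)\lr{f_j,fu}$. Then
\[
\lim_{J\to\infty}\ \lim\frac1N\sum_X\Big\lVert f(X/N)c_{X\up}\widehat M\Psi-\frac1N\sum_{j\le J}f_j(X/N)\,c_\dn^*(\alpha_X)\widehat{M_j}\Psi\Big\rVert^2=0 .
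\]
The same holds with $c_{X\dn}$ and $-c_\up^*(\alpha_X)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By approximation in $\ell^1$, we may take $F,F'$ finitely supported. After normal ordering, $c(F)c^*(F')$ equals $\lr{F,F'}$ plus non-constant monomials. In each of these, an annihilation operator acts on $\Phi$ or on $\Phi'$. By Cauchy--Schwarz, they contribute $O(N^{-3}N^{3/2}N^{1/2})$.

(b) A monomial contributes at most
\[
\sum_X\norm{c_{X+x,\sigma'}\Phi}\,\norm{c_{X+y,\sigma}c_{X+z,\sigma}\Psi}\ls N^{1/2}\norm\Phi\,\lr{y-z}^{k_0}N^{-1/2}.
\]

(c) Let $\beta(x,y)=N^{-3/2}f(\frac{x+y}{2N})\alpha'(x-y)$ with $\alpha'$ rapidly decaying. Replacing the argument of $f$ by $x/N$ changes $\beta$ by $O(N^{-1})$ in $\ell^2$. So \eqref{Yang} and Lemma~\ref{lem:apriori}(c) give
\[
N^{-1/2}B(\beta)\Psi=\lr{\alpha',\alpha}\,\sbb(f)\Psi+O(N^{-1}).
\]
The choice $\alpha'=\alpha$ gives the first bound. For the second, the eigenvalue equation for $\alpha$ yields, with $Z=\frac{x+y}{2N}$ and $r=x-y$,
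\begin{equation}\label{Hbeta}
H\beta_f=N^{-3/2}\sum_i\Big(2f(Z)-f\big(Z+\tfrac{e_i}{2N}\big)-f\big(Z-\tfrac{e_i}{2N}\big)\Big)\big(\alpha(r+e_i)+\alpha(r-e_i)\big).
\end{equation}
The first bracket is $-\frac1{4N^2}\partial_i^2f(Z)+O(N^{-4})$. The scalar product of the second with $\alpha$ is $4\kappa$.

(d) The commutators of $\widehat M$ with $c_{X\sigma}$ and $c_\sigma^*(\alpha_X)$ are $O(N^{-2})$, so it suffices to treat $M=1$. By Lemma~\ref{lem:apriori}(b), we may replace $c_{X\up}\Psi$ by $c_\dn^*(\alpha_X)b_X\Psi$. By Lemma~\ref{lem:apriori}(c), the $\F$-valued function $W(X)=Nb_X\Psi$ satisfies
\[
N^{-3}\sum_X\Big(\norm{W(X)}^2+N^2\sum_i\norm{W(X+e_i)-W(X)}^2\Big)\ls1 .
\]
For scalar $W$ with this bound, the step functions with values $f(X/N)W(X)$ on cubes of side $1/N$ form a precompact subset of $L^2(\R^3)$, by the Kolmogorov--Riesz criterion. They are thus uniformly approximated by their projections onto $f_1,\dots,f_J$. This is a norm bound for a linear map between Hilbert spaces, so it extends to $\F$-valued $W$. By (c), the $j$-th coefficient is $\sbb(\overline ff_j)\Psi+o(1)=\sa(\overline ff_j)\Psi+o(1)$.
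\end{proof}

\subsection{Microscopic structure}

We first take a weak limit of the field $N^{1/2}\bA_X\Psi$, whose squared norm is $N\lr{\Psi,H\Psi}$. For $F\in\K$ with $\int\norm{F_s}_{\ell^1}^2\dd\nu<\infty$, define $c^*(F)$ componentwise. Lemma~\ref{lem:basic}(a) extends to such $F$ by approximation. With Lemma~\ref{lem:mu}, it shows that the test fields
\[
N^{-3/2}f(X/N)\,c^*(F)_X\widehat M\Psi
\]
have, in the limit, the same scalar products as the tensors $M\otimes f\otimes F$. By the Riesz theorem, there is $\Xi\in L^2(\mu)\otimes L^2(\R^3)\otimes\K$ with
\begin{equation}\label{Xi}
\begin{split}
\lr{M\otimes f\otimes F,\Xi}&=\lim\frac1N\sum_X\overline{f(X/N)}\,\big\langle c^*(F)_X\widehat M\Psi,\bA_X\Psi\big\rangle,\\
\norm\Xi^2&\le\lim N\lr{\Psi,H\Psi}.
\end{split}
\end{equation}

Next we extract the wave function of two colliding pairs. Fix $M$ and $f$, and put $\Phi=\widehat M\Psi$. For rapidly decaying $F\in\F_2$, define
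\begin{equation}\label{psi}
\lr{F,\psi}:=\lim\lr{\Phi,\mathcal C_F\Psi},\qquad\mathcal C_F=\frac1N\sum_X\overline{f(X/N)}\,c(F)_X .
\end{equation}
By Cauchy--Schwarz and Lemma~\ref{lem:apriori}(a),
\begin{equation}\label{CF}
\norm{\mathcal C_F\Psi'}\ls N^{1/2}\norm{H^{1/2}\Psi'}\qquad\text{for all }\Psi'\in\F_N,
\end{equation}
with a constant given by a weighted $\ell^1$ norm of $F$. Hence $\psi$ is tempered. It is invariant, because translating $F$ changes $f$ only by $O(N^{-1})$.

\begin{lem}\label{lem:micro}
Let $\lambda=\int\overline M\,\lr{f,u^2}\dd\mu$. Then $\lr{M\otimes f\otimes\xi,\Xi}=\lambda g/2$. If $\Psi$ lies in the subspace $\{H\le N^{-1/2}\}$, then also $\lr{G,\psi}=\lambda g$.
\end{lem}

\begin{proof}
We verify the hypotheses of Lemma~\ref{lem:four}(b).

\emph{Finite energy.} Let $\K'\subset\K$ be the subspace whose three components have particle numbers $(2,2)$, $(0,2)$ and $(2,0)$. It contains $\xi$. Take $F\in\K'$ with finitely many non-zero coefficients, each in $C_c(\R)$. After normal ordering, $c(F)\bA$ equals $c(\bA^*F)$ plus an operator as in Lemma~\ref{lem:basic}(b). Comparing \eqref{Xi} with \eqref{psi}, we get
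\[
\lr{M\otimes f\otimes F,\Xi}=\lr{F,\bA\psi}.
\]
Therefore $\bA\psi\in\K$, and the identity extends to all $F\in\K'$, including $F=\xi$.

\emph{Behaviour at infinity.} Let $v$ be supported in $\{|r|\le R\}$, and let $\hat v(p)=\sum_rv(r)\mathrm e^{\ii p\cdot r}$. Then
\[
\sum_rv(r)\rho_\psi(r)=\lim\frac1N\sum_X\overline{f(X/N)}\,\big\langle\Phi,b_X\,(\hat v(p)b)_X\Psi\big\rangle,
\]
where $\hat v(p)$ acts as a Fourier multiplier on $X\mapsto b_X$. As in \cite[Section~5.2.3]{Bossmann}, we subtract a spread-out function with the same integral and write the rest as a divergence. With $\theta$ as in the proof of Lemma~\ref{lem:four} and $K\ge1$,
\[
\hat v(p)=\hat v(0)\,\theta\Big(\frac{Np}K\Big)+\sum_i\tau_i(p)(\mathrm e^{\ii p_i}-1),\qquad
\tau_i(p)=\Big(\hat v(p)-\hat v(0)\,\theta\Big(\frac{Np}K\Big)\Big)\frac{\mathrm e^{-\ii p_i}-1}{\varepsilon(p)} .
\]

For large $N$, the first part contributes
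\[
\hat v(0)\,N^{-4}\sum_{X,Y}\overline{f(X/N)}\;k\Big(\frac{X-Y}N\Big)\lr{\Phi,b_Xb_Y\Psi},
\]
where $k$ is the convolution kernel of $\theta(-\ii\nabla/K)$. Expand the Schwartz function $\overline{f(x)}k(x-y)$ in products of Hermite functions, and apply Lemma~\ref{lem:basic}(c) to each factor. The limit is $\hat v(0)\int\overline M\lr{f,u\,(k*u)}\dd\mu$, which tends to $\hat v(0)\lambda$ as $K\to\infty$.

For the second part, let $T$ be the operator $\overline{f(X/N)}\,\tau_i(p)$ on $\ell^2(\Z^3)$. The commutator $[b_X,b_Y^*]$ vanishes for $X\ne Y$ and is at most $\alpha(0)^{-2}$ for $X=Y$. Hence
\[
\sum_Y\Big\lVert\sum_X\overline{T(X,Y)}\,b_X^*\Phi\Big\rVert^2\ls N\norm T^2+\norm T_{\mathrm{HS}}^2 .
\]
Together with Lemma~\ref{lem:apriori}(c), this gives
\[
\frac1N\Big|\sum_{X,Y}T(X,Y)\big\langle b_X^*\Phi,(b_{Y+e_i}-b_Y)\Psi\big\rangle\Big|\ls N^{-1}\norm T+N^{-3/2}\norm T_{\mathrm{HS}},
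\]
with a constant independent of $v$ and $K$. Here $\norm T\le C_v(1+N/K)$, and
\[
\lim N^{-3/2}\norm T_{\mathrm{HS}}\ls\norm{\hat v/|p|}_{L^2}\ls R\norm v_{\ell^2}.
\]
For the last inequality, split the integral at $|p|=1/R$ and use $\norm{\hat v}_\infty\ls R^{3/2}\norm v_{\ell^2}$. Letting $K\to\infty$, we conclude that $|\sum_rv(r)(\rho_\psi(r)-\lambda)|\le CR\norm v_{\ell^2}$. This is \eqref{growth}, and the first claim follows.

\emph{The scattering equation.} Suppose now that $\Psi$ lies in $\{H\le N^{-1/2}\}$. For finitely supported $F\in\F_2$, the operator $[c(F),H]-c(HF)$ is as in Lemma~\ref{lem:basic}(b). Thus
\[
\lr{HF,\psi}=\lim\big(\lr{\Phi,\mathcal C_FH\Psi}-\lr{H\Phi,\mathcal C_F\Psi}\big).
\]
By \eqref{CF}, $\norm{\mathcal C_FH\Psi}\ls N^{-1/2}$ and $\norm{\mathcal C_F\Psi}\ls1$. By \eqref{BH} and \eqref{Hbeta}, $\norm{[\sa(f'),H]}\ls N^{-1}$ for $f'\in\Sw$ on sectors with $N+O(1)$ particles of each spin. Therefore $\norm{H\Phi}\to0$. This proves $H\psi=0$, and the second claim follows.
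\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

The statement on the densities follows from Lemma~\ref{lem:basic}(d) with $M=1$, Lemma~\ref{lem:basic}(a) and Parseval's identity. For the energy, we compute the components of $\Xi$ along four orthogonal vectors in $\K$. By Lemma~\ref{lem:micro}, the partial scalar product with $\xi$ is
\begin{equation}\label{xicomp}
\lr{\xi,\Xi}_\K(u,x)=\tfrac g2\,u(x)^2 .
\end{equation}

Let $\zeta_i\in\K$ be the image under $\bA$ of the tempered two-body vector $\frac{x_i+y_i}2\alpha(x-y)$. Only its first component is non-zero, and this has two particles, so $\zeta_i\perp\xi$. Since $D_s$ annihilates $\alpha(x-y)$, Taylor's formula gives
\begin{equation}\label{Taylor}
\bA_X\beta_f=N^{-5/2}\sum_i\partial_if(X/N)\,(\zeta_i)_X+O\big(N^{-7/2}\lr{X/N}^{-2}\big).
\end{equation}
The remainder decays rapidly around $X$ and is polynomially bounded in $s$. By \eqref{Hbeta}, $\sum_X\norm{N\bA_X\beta_f}^2=N^2\lr{\beta_f,H\beta_f}\to\kappa\norm{\nabla f}_2^2$. With the symmetries of the cubic lattice, this shows that $\lr{\zeta_i,\zeta_j}=\kappa\delta_{ij}$.

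By \eqref{Xi} and \eqref{Taylor},
\[
\sum_i\lr{M\otimes\partial_if\otimes\zeta_i,\Xi}
=\lim N^{3/2}\sum_X\int\big\langle\widehat M\Psi,B(D_{s,X}\beta_f)\,D_{s,X}\Psi\big\rangle\dd\nu .
\]
For the one-body operator $D=D_{s,X}$, we have $B(\beta)D=B(D^*\beta)+DB(\beta)$. The second term contributes $O(N^{-1})$ by Lemma~\ref{lem:basic}(b). The first terms add up to $B(H\beta_f)$ by Proposition~\ref{prop:sos}. By Lemma~\ref{lem:basic}(c), the limit is therefore $\int\overline M\lr{-\kappa\Delta f,u}\dd\mu$.

So for $\mu$-almost every $u$, the square integrable vector field $\mathcal Z_i=\lr{\zeta_i,\Xi}_\K(u,\cdot)$ satisfies $\operatorname{div}\mathcal Z=\kappa\Delta u$. It follows that $u\in H^1$ and $\norm{\mathcal Z}_2\ge\kappa\norm{\nabla u}_2$. Bessel's inequality and \eqref{xicomp} now give
\[
\lim N\lr{\Psi,H\Psi}\ge\norm\Xi^2\ge\int\Big(\frac1\kappa\norm{\mathcal Z}_2^2+\frac2g\Big\lVert\frac g2u^2\Big\rVert_2^2\Big)\dd\mu\ge\int\E\dd\mu .
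\]
This completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:comm}}

By \eqref{BH},
\[
N^2[\sa(f),H]=N^{3/2}B(H\beta_f)+N^{3/2}\mathcal R(\beta_f).
\]
The bound on the single commutator follows from Lemma~\ref{lem:basic}(b) and (c). The double commutator is $N^{-1}[B(\beta_f),\mathcal R(\beta_f)]$. This is a sum over $X$ of operators that annihilate two particles of each spin near $X$, with rapidly decaying kernels of size $N^{-4}\lr{X/N}^{-2}$. By Lemma~\ref{lem:apriori}(a), its action on $\Psi$ is $O(N^{-4}N^{3/2}N^{-1/2})$, as claimed.

In the limit, the term $B(H\beta_f)$ yields the kinetic part by Lemma~\ref{lem:basic}(c). In $\mathcal R(\beta_f)$, we move the argument of $f$ to the position of the creation operator, which costs $O(N^{-1})$ by Lemma~\ref{lem:basic}(b). We are left with
\[
U\alpha(0)\sum_{X,\sigma}\big\langle f(X/N)c_{X\sigma}\widehat M\Psi,\;c_\sigma(\alpha_X)b_X\Psi\big\rangle .
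\]
The second entry has $\ell^2$ norm $O(N^{-1/2})$ in $X$. So we may insert the approximation of Lemma~\ref{lem:basic}(d) in the first entry, with an error that vanishes as $J\to\infty$. The two spins give equal contributions. With $G$ from \eqref{Hpsi0} and Lemma~\ref{lem:micro}, the result is
\[
\sum_{j\le J}\lim\frac1N\sum_X\overline{f_j(X/N)}\,\big\langle\widehat{M_j}\Psi,c(G)_X\Psi\big\rangle
=g\int\overline M\sum_{j\le J}\lr{fu,f_j}\lr{f_j,u^2}\dd\mu .
\]
By Proposition~\ref{prop:lower}, $\int\norm u_4^4\dd\mu<\infty$. Dominated convergence therefore gives the limit $g\int\overline M\lr{f,|u|^2u}\dd\mu$ as $J\to\infty$.\qed

\subsection{Proof of Proposition~\ref{prop:trial}}\label{sec:trial}

Write $\psi=\psi_0+\sum_YF_Y$ with $F$ finitely supported. We add the correlations to the BCS state to first order:
\[
\Psi=\Omega_N+\mathcal T\Omega_{N-2},\qquad
\Omega_n=\frac{B^*(\beta_\varphi)^n\Omega}{\sqrt{n!}},\qquad
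\mathcal T=N^{-2}\sum_Y\varphi(Y/N)^2c^*(F)_Y .
\]
Below, $N-4\le n\le N$. Bounds that depend on $X$ tacitly contain a factor $\lr{X/N}^{-k}$ with arbitrary $k$, and a polynomial in $s$.

Let $\varsigma_j$ be the singular values of $\beta_\varphi$. Then $\norm{\Omega_n}^2$ is the sum of $\varsigma_{j_1}^2\cdots\varsigma_{j_n}^2$ over distinct indices. Since $\varsigma_j^2\ls N^{-3}$, the terms with a repeated index would add only $O(n^2N^{-3})$. Hence $\norm{\Omega_n}\to1$. Next,
\begin{equation}\label{cOmega}
c_{X\up}\Omega_n=\sqrt n\,c_\dn^*(\beta_\varphi(X,\cdot))\,\Omega_{n-1},
\end{equation}
and similarly for $c_{X\dn}$. The operator in front of $\Omega_{n-1}$ has norm $O(N^{-1})$. Applying this twice gives $\norm{\mathcal T^*\Omega_n}\ls N^{-1}$. Since $F$ has finite support, $\norm{[\mathcal T^*,\mathcal T]}\ls N^{-1}$. Consequently,
\[
\norm{\mathcal T\Omega_n}\ls N^{-1/2}\qquad\text{and}\qquad\norm\Psi\to1 .
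\]

We claim that
\begin{equation}\label{Atrial}
\bA_X\Psi=N^{-2}\sum_i\partial_i\varphi(X/N)\,c^*(\zeta_i)_X\Omega_{N-1}+N^{-2}\varphi(X/N)^2c^*(\bA\psi)_X\Omega_{N-2}+O(N^{-5/2}).
\end{equation}
For $D=D_{s,X}$,
\[
D\Psi=\sqrt N\,B^*(D\beta_\varphi)\Omega_{N-1}+[D,\mathcal T]\Omega_{N-2}+\sqrt{N-2}\,B^*(D\beta_\varphi)\mathcal T\Omega_{N-3}.
\]
By \eqref{Taylor} and $D\psi_0=0$, these three terms correspond to the three terms of \eqref{Atrial}.

For $P^\sigma_{s,X}$, move the two annihilation operators to the vacuum, using \eqref{cOmega}. Acting on $\Omega_N$, they give the part of \eqref{Atrial} that contains $\psi_0$. Acting on $\mathcal T\Omega_{N-2}$, they give the part with $\psi-\psi_0$ if both are contracted with $\mathcal T$. If exactly one is, the term is $O(N^{-2}N^{-1})$. If neither is, the term is $O(N^{-2})\norm{\mathcal T\Omega_{N-4}}$. This proves \eqref{Atrial}.

Lemma~\ref{lem:basic}(a) and \eqref{unfold} now yield
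\[
N\lr{\Psi,H\Psi}\to\kappa\norm{\nabla\varphi}_2^2+(\psi,H\psi)\norm\varphi_4^4 .
\]
In the same way, $c_{X\up}\Psi=N^{-1}\varphi(X/N)c_\dn^*(\alpha_X)\Omega_{N-1}+O(N^{-3/2})$, and similarly for spin down. Hence $N\lr{\Psi,(H^V-H)\Psi}\to\int V|\varphi|^2$. It remains to normalise $\Psi$.\qed

\section{Stability for point interactions}\label{sec:point}

Proposition~\ref{prop:sos} holds for all $U>U_c$, so it survives the continuum limit $U\downarrow U_c$. Consider $n+m$ fermions of two species in $\R^3$, all of mass $\frac12$, with a point interaction between the species. Their energy is defined by a quadratic form \cite{DFT}, and it is not obvious that this form is bounded below. Moser and Seiringer proved this for $m=1$ \cite{MS1} and for $n=m=2$ \cite{MS2}, and they left the general case open.

We recall the part of the form that decides the question. Let $\vartheta(P,\mathbf p',\mathbf k')$ be continuous and compactly supported. Assume it is antisymmetric in the $n-1$ momenta $\mathbf p'$ and in the $m-1$ momenta $\mathbf k'$. Put
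\[
\vartheta_{ij}(\mathbf p,\mathbf k)=(-1)^{i+j}\vartheta(p_i+k_j,\mathbf p_{\ne i},\mathbf k_{\ne j}),
\]
and for $E>0$,
\[
T_E(\vartheta)=\pi^2nm\int\sqrt{\tfrac14|P|^2+\tfrac12\big(|\mathbf p'|^2+|\mathbf k'|^2+E\big)}\;|\vartheta|^2
-\sum_{(i,j)\ne(i',j')}\int\frac{\overline{\vartheta_{ij}}\,\vartheta_{i'j'}}{|\mathbf p|^2+|\mathbf k|^2+E}.
\]
At scattering length $a_2$, the energy form plus $E$ is the sum of a non-negative term and of $T_E(\vartheta)-\pi^2nm\,a_2^{-1}\norm\vartheta^2$, where $\vartheta$ is the coefficient of the singular part of the wave function.

\begin{cor}
For all $n,m\ge1$ and $E>0$,
\[
T_E(\vartheta)\ge\pi^2nm\sqrt{\frac E{n+m}}\;\norm\vartheta^2 .
\]
Thus the energy is non-negative if $a_2^{-1}\le0$, and it is at least $-(n+m)a_2^{-2}$ if $a_2>0$.
\end{cor}

\begin{proof}
Let $e=2E/(n+m)$. For small $h>0$, choose $U$ such that $E_b=h^2e$, and rescale momenta to the torus $[-\pi/h,\pi/h]^3$. Let $\varepsilon_h=h^{-2}\varepsilon(h\,\cdot)$, and let $K_h$ be the total kinetic energy with this dispersion. Let $\mathcal I_{ij}$ denote integration over the relative momentum at fixed $p_i+k_j$. By \eqref{Eb}, the inequality $H\ge0$ says that every $\phi$ which is antisymmetric in each species satisfies
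\[
\sum_{i,j}\norm{\mathcal I_{ij}\phi}^2\le I_h\,\lr{\phi,(K_h+E)\phi},\qquad I_h=\int\frac{\mathrm dp}{2\varepsilon_h(p)+e}.
\]
Take $\Theta=\sum_{i,j}\vartheta_{ij}$ and $\phi=(K_h+E)^{-1}\Theta$. Since $\lr{\Theta,\phi}=\sum_{i,j}(-1)^{i+j}\lr{\vartheta,\mathcal I_{ij}\phi}$, Cauchy--Schwarz gives
\[
nm\,I_h\norm\vartheta^2-\lr{\Theta,(K_h+E)^{-1}\Theta}\ge0 .
\]

Now let $h\to0$. The off-diagonal terms have compactly supported integrands, so they converge to those in $T_E$. In each diagonal term, $|\vartheta|^2$ is multiplied by
\[
\int\Big(\frac1{2\varepsilon_h(p)+e}-\frac1{\varepsilon_h(\frac P2+p)+\varepsilon_h(\frac P2-p)+K_h'+E}\Big)\dd p,
\]
where $K_h'$ is the kinetic energy of $\mathbf p',\mathbf k'$. On the support of $\vartheta$, the two denominators differ by a bounded amount, so the integrand is $O(\lr p^{-4})$. By dominated convergence, the integral tends to
\[
\pi^2\Big(\sqrt{\tfrac14|P|^2+\tfrac12(|\mathbf p'|^2+|\mathbf k'|^2+E)}-\sqrt{e/2}\Big).
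\]
This gives the stated inequality.
\end{proof}

\end{document}
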